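# A short proof of Spencer's theorem in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jain, Sah and Sawhney showed that, given $A\in[-1,1]^{m\times n}$, a coloring of discrepancy $O(\sqrt{n\log(m/n+2)})$ can be found in time $\tilde O(\operatorname{nnz}(A)+n)$. We give a short, self-contained proof for all $m$ and $n$, which also removes the logarithmic factors from the running time. The algorithm draws a random coloring, randomly rounds its row sums, and offers each sign a single Metropolis flip. The flipped signs form a partial coloring. The only result quoted in the proof is Hoeffding's inequality.

## 1. Introduction

Let $A\in[-1,1]^{m\times n}$ have columns $a_1,\dots,a_n$. Each column is given as a list of its nonzero entries, and $\operatorname{nnz}(A)$ is the total number of these entries.

**Theorem 1.** *For all $m,n\ge1$, the randomized algorithm of Section 2 uses $O(\operatorname{nnz}(A)+n)$ operations in expectation, and its output $v\in\{\pm1\}^n$ always satisfies*
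$$
\max_{t\le n}\Big\|\sum_{j\le t}v_ja_j\Big\|_\infty\le 51\sqrt{n\ln(m/n+2)}. \tag{1}
$$

Take $t=n$, and stop the algorithm after twice its expected time bound. By Markov's inequality, this gives $\|Av\|_\infty=O(\sqrt{n\log(m/n+2)})$ with probability at least $1/2$, in worst-case time $O(\operatorname{nnz}(A)+n)$. This is the main theorem of Jain, Sah and Sawhney [8, Theorem 1.1], with $O$ in place of $\tilde O$.

In Section 2, real arithmetic and biased coin tosses have unit cost. Section 3 shows that words of logarithmic length suffice.

### Previous results

Spencer [14] proved that colorings of discrepancy $O(\sqrt{n\log(m/n+2)})$ exist, using Beck's partial coloring method [5]. Polynomial-time algorithms were found by Bansal [4] (for $m=O(n)$), Lovett and Meka [12], Rothvoss [13], and Eldan and Singh [7].

To my knowledge, there are two previous near-linear-time proofs covering all $m$ and $n$.

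* **Jain, Sah and Sawhney [8]** prove a stability theorem for the Eldan–Singh linear program, using a counting version of Spencer's theorem and Gaussian concentration. They solve the program by multiplicative weights, a width reduction, and a stochastic primal–dual method with a sampling data structure. Sparse columns are treated separately by the algorithm of [3].
* **Jambulapati, Reis and Tian [9, Theorem 8]** obtain time $\operatorname{nnz}(A)\log^5 n$, up to lower-order factors. They use an approximate version of Gaussian partial coloring, stochastic mirror descent, and the preliminary reductions of [8].

Linear time is known when $m=O(n)$. Smirnov and Vershynin [15] used a stationary Metropolis walk in a cube to produce partial colorings; in our setting these have discrepancy $O(\sqrt m)$. Altschuler and Tikhomirov [2] combined such a walk with a three-way coupling of Aden-Ali [1] and a doubly exponential bump density. Their algorithm is online, uses a linear expected number of operations, and gives a full coloring of prefix discrepancy $O(\sqrt{\max(m,n)})$. This guarantee does not reach Spencer's bound when $m/n\to\infty$.

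### What is new

The main contribution is the proof. It uses no existence theorem for colorings, convex geometry, optimization method or linear system. Its only data structures are arrays and lists, and it has no case distinction on sparsity or on $m/n$. To my knowledge, the running time $O(\operatorname{nnz}(A)+n)$ for all $m$ and $n$ is also new. Unlike the algorithm of [2], ours is not online.

The idea is to make Spencer's pigeonhole argument algorithmic. That argument sorts colorings $x$ into buckets by rounding $Ax$. It then finds two distant colorings $x,x'$ in one bucket and uses $(x-x')/2$ as a partial coloring.

We make the rounding random. Draw $x$ first and its bucket $b$ second. Then $x$ is already an exact sample from the conditional distribution given $b$, so a Metropolis chain for that distribution starts in equilibrium. We show that flipping one sign changes the distribution of the bucket only slightly. Hence most proposed flips are accepted, and one pass over the coordinates produces $x'$. No mixing estimate is needed.

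Several ingredients come from earlier work. Bounding Metropolis rejections by a total variation distance in equilibrium is the argument of [15]; stationary walks were used for discrepancy earlier in [11]. The use of Hellinger distance for product measures is standard, and squared tent weights also appear in [10]. Collapsing an interval of typical row sums to zero is a soft form of Spencer's central bucket. Dupré la Tour [6] uses the same collapse in a rejection sampler for pairs of colorings.

The new step is to run the Metropolis chain on colorings conditioned on a random bucket, rather than on a point of $\mathbb R^m$. Only rows with atypically large sums can then cause a rejection. This is what replaces $\sqrt m$ by $\sqrt{n\log(m/n+2)}$.

## 2. The proof

Write $t_+=\max(t,0)$, and let $x^{\oplus j}$ denote $x$ with its $j$th sign flipped. Hoeffding's inequality states that, for $a\in[-1,1]^n$, $\lambda>0$ and uniformly random $x\in\{\pm1\}^n$,
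$$
\Pr\big(|\langle a,x\rangle|>\lambda\big)\le 2e^{-\lambda^2/(2n)}. \tag{2}
$$

### 2.1. Random rounding

For $t=k+\theta$ with $k\in\mathbb Z$ and $0\le\theta<1$, define a probability distribution $p_t$ on $\mathbb Z$ by
$$
p_t(k)=\frac{(1-\theta)^2}{\theta^2+(1-\theta)^2},\qquad
p_t(k+1)=\frac{\theta^2}{\theta^2+(1-\theta)^2}.
$$
Round a vector $z\in\mathbb R^m$ by rounding its coordinates independently. The result has distribution
$$
P_z(b)=\prod_{i=1}^m p_{z_i}(b_i),\qquad b\in\mathbb Z^m.
$$
If $P_z(b)>0$, then $\|z-b\|_\infty<1$. We use squared weights because they make $P_z$ Lipschitz in the *Euclidean* norm.

**Lemma 2.** *For all $z,w\in\mathbb R^m$,*
$$
\sum_b\big(P_z(b)-P_w(b)\big)_+\le 2\|z-w\|_2 .
$$

*Proof.* As $t$ runs from $k$ to $k+1$, the unit vector $\sqrt{p_t}\in\ell_2(\mathbb Z)$ moves along a quarter circle from the basis vector $e_k$ to $e_{k+1}$. Its speed is
$$
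\frac{d}{d\theta}\arctan\frac{\theta}{1-\theta}=\frac1{\theta^2+(1-\theta)^2}\le2 .
$$
Hence $\|\sqrt{p_s}-\sqrt{p_t}\|_2\le2|s-t|$ for all real $s,t$.

Put $c_i=\langle\sqrt{p_{z_i}},\sqrt{p_{w_i}}\rangle\in[0,1]$. Then
$$
\big\|\sqrt{P_z}-\sqrt{P_w}\big\|_2^2
=2\Big(1-\prod_i c_i\Big)
\le\sum_i2(1-c_i)
=\sum_i\big\|\sqrt{p_{z_i}}-\sqrt{p_{w_i}}\big\|_2^2
\le4\|z-w\|_2^2 .
$$
The sum in the lemma equals $\frac12\|P_z-P_w\|_1$. By Cauchy–Schwarz, this is at most
$$
\tfrac12\big\|\sqrt{P_z}+\sqrt{P_w}\big\|_2\,\big\|\sqrt{P_z}-\sqrt{P_w}\big\|_2\le 2\|z-w\|_2. \qquad\blacksquare
$$

### 2.2. One sweep

Fix $\lambda\ge4\sqrt{n\ln(m/n+2)}$. Define
$$
\psi(t)=\operatorname{sgn}(t)\,(|t|-1)_+,\qquad
G(x)_i=\psi\big((Ax)_i/\lambda\big)\quad(1\le i\le m).
$$
The function $\psi$ is $1$-Lipschitz, vanishes on $[-1,1]$, and satisfies $|\psi(t)-t|\le1$.

> **Sweep$(A,\lambda)$**
>
> 1. Draw $x\in\{\pm1\}^n$ uniformly. Then draw $b\sim P_{G(x)}$.
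> 2. For $j=1,\dots,n$: with probability
> $$\min\Big\{1,\ \frac{P_{G(x^{\oplus j})}(b)}{P_{G(x)}(b)}\Big\},$$
> set $y_j=x_j$ and then replace $x$ by $x^{\oplus j}$. Otherwise set $y_j=0$.
> 3. Return $y\in\{-1,0,1\}^n$.

The bucket $b$ never changes. The denominator $P_{G(x)}(b)$ is positive initially. It stays positive, because a flip that would make it zero is never accepted.

**Lemma 3.** *The sweep has the following properties.*

*(a) For every $t\le n$, we always have $\big\|\sum_{j\le t}y_ja_j\big\|_\infty\le2\lambda$.*

*(b) For every $j$, we have $\Pr(y_j=0)\le1/4$.*

*(c) It uses $O(\operatorname{nnz}(A)+n)$ operations.*

*Proof.* (a) At all times $P_{G(x)}(b)>0$, so
$$
\|Ax/\lambda-b\|_\infty\le\|Ax/\lambda-G(x)\|_\infty+\|G(x)-b\|_\infty\le2 .
$$
Thus any two values taken by $Ax$ during the sweep differ by at most $4\lambda$ in each coordinate. The initial value of $Ax$ minus its value after step $t$ is $2\sum_{j\le t}y_ja_j$.

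(b) Initially, the pair $(x,b)$ has distribution $\pi(x,b)=2^{-n}P_{G(x)}(b)$. Suppose it has this distribution just before step $j$. That step moves probability mass
$$
\min\{\pi(x,b),\ \pi(x^{\oplus j},b)\}
$$
from $(x,b)$ to $(x^{\oplus j},b)$, and moves the same mass in the opposite direction. By induction, the distribution is therefore $\pi$ before every step.

The probability that $y_j=0$ is the total mass that does not move. By Lemma 2,
$$
\Pr(y_j=0)=\sum_{x,b}\big(\pi(x,b)-\pi(x^{\oplus j},b)\big)_+
\le2\,\mathbb E\,\|G(x)-G(x^{\oplus j})\|_2, \tag{3}
$$
where the expectation is over uniform $x$.

The $i$th coordinate of $G(x)-G(x^{\oplus j})$ has absolute value at most $2/\lambda$. It is zero unless $|(Ax)_i|>\lambda$ or $|(Ax^{\oplus j})_i|>\lambda$. By (2), this event has probability at most $4e^{-\lambda^2/(2n)}$.

Put $r=m/n$. Our choice of $\lambda$ gives $\lambda^2\ge8n$ and $e^{-\lambda^2/(2n)}\le(r+2)^{-8}$. Squaring (3) and applying Cauchy–Schwarz, we obtain
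$$
\Pr(y_j=0)^2\le4\cdot m\cdot\frac4{\lambda^2}\cdot4e^{-\lambda^2/(2n)}
\le\frac{8r}{(r+2)^8}\le\frac{8}{2^7}=\frac1{16}.
$$

(c) Store $Ax$ and $b$ in arrays, initialized by a constant number of passes over the nonzero entries. Zero rows have $G(x)_i=b_i=0$ and need never be accessed. Flipping $x_j$ affects only the rows in the support of $a_j$, so the factors from all other rows cancel in the acceptance ratio. Computing this ratio and updating $Ax$ therefore take $O(1+\operatorname{nnz}(a_j))$ operations. $\blacksquare$

### 2.3. The full coloring

> **Color$(A)$**
>
> Start with $J=\{1,\dots,n\}$. While $J$ is nonempty:
>
> 1. Put $s=|J|$. Run Sweep on the columns in $J$, in their original order, with $\lambda=4\sqrt{s\ln(m/s+2)}$.
> 2. If at least half of the $y_j$ are nonzero, *keep* the sweep: for each $j$ with $y_j\ne0$, set $v_j=y_j$ and remove $j$ from $J$. Otherwise discard the sweep.
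>
> Return $v$.

*Proof of Theorem 1.* **Running time.** Condition on everything that happened before a given sweep. By Lemma 3(b) and Markov's inequality, the sweep is discarded with probability at most $1/2$. Each $j\in J$ is thus removed with probability at least $1-\frac14-\frac12=\frac14$.

Consequently, each column takes part in at most four sweeps in expectation. By Lemma 3(c), the expected total cost is
$$
O\Big(\sum_{j=1}^n\big(1+\operatorname{nnz}(a_j)\big)\Big)=O(\operatorname{nnz}(A)+n).
$$

**Discrepancy.** Number the kept sweeps $k=0,1,2,\dots$. Sweep $k$ has $s\le2^{-k}n$ columns. The function $s\mapsto s\ln(m/s+2)$ is increasing on $(0,\infty)$: with $u=m/s$, its derivative is $\ln(u+2)-\frac u{u+2}$, and $\ln(u+2)\ge1-\frac1{u+2}$.

Put $r=m/n$ and $L=\ln(r+2)$. Since $2^kr+2\le(r+2)^{k+1}$, the parameter of sweep $k$ satisfies
$$
\lambda_k\le4\sqrt{2^{-k}n\ln(2^kr+2)}\le4\sqrt{nL}\;q^k\sqrt{k+1},\qquad q=2^{-1/2}.
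$$

Each prefix sum of the final coloring is a sum of prefix sums, one from each kept sweep. By Lemma 3(a) and Cauchy–Schwarz, its $\ell_\infty$ norm is at most
$$
\sum_k2\lambda_k
\le8\sqrt{nL}\,\Big(\sum_{k\ge0}q^k\Big)^{1/2}\Big(\sum_{k\ge0}(k+1)q^k\Big)^{1/2}
=\frac{8\sqrt{nL}}{(1-q)^{3/2}}<51\sqrt{nL}. \qquad\blacksquare
$$

## 3. Finite precision

Consider a RAM with $\Theta(\log(m+n))$-bit words, on which integer arithmetic, floating-point arithmetic and drawing a random word have unit cost.

**Proposition 4.** *In this model, one can find in worst-case time $O(\operatorname{nnz}(A)+n)$, with probability at least $1/2$, a coloring satisfying (1) with $104$ in place of $51$.*

*Proof.* Let $N=\operatorname{nnz}(A)+n$. We may assume $A\ne0$. Ignoring zero rows only improves (1), so we may also assume $m\le N$. Make two changes to the algorithm.

* Truncate every entry toward zero to a multiple of $1/Q$, where $Q$ is the power of two with $n\le Q<2n$. This changes each signed prefix sum by at most $1$ in each coordinate.
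* Replace each $\lambda$ by an integer in $[\lambda,2\lambda]$, as Lemma 3 allows. At most $1+\log_2n$ values are needed, and computing them takes $(\log N)^{O(1)}=O(N)$ time in total.

The discrepancy is now at most $102\sqrt{nL}+1\le104\sqrt{nL}$. Stop this algorithm after $T=O(N)$ operations, where $T$ is four times its expected time bound. With exact coins, it finishes with probability at least $3/4$, and it tosses at most $T$ coins.

The numbers $(Ax)_i$ and $G(x)_i$ are multiples of $1/Q$ and $1/(Q\lambda)$ respectively, and can be stored exactly in $O(\log N)$ bits. Each coin has bias $\min\{1,R\}$, where $R$ is a product of $d=O(N)$ ratios of nonnegative $O(\log N)$-bit integers.

A zero factor is detected exactly. Otherwise, floating-point arithmetic with $\ell$-bit mantissas computes $R$ in $O(d)$ operations, with relative error $O(d2^{-\ell})$ whenever $2^\ell\ge d$. The exponents have size $O(d\log N)$, so they fit in $O(\log N)$ bits. Taking $\ell$ to be a sufficiently large multiple of $\log N$, we can therefore simulate each coin with error at most $1/(4T)$ in its bias, at the same asymptotic cost.

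Couple the exact and simulated runs coin by coin. They differ with probability at most $1/4$, so the simulated run succeeds with probability at least $1/2$. $\blacksquare$
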